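\documentclass[a4paper]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumerate}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\LI}{\mathcal{L}}
\newcommand{\Ah}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Hec}{\mathcal{H}}
\newcommand{\NN}{\mathsf{N}}
\newcommand{\Fl}{\mathcal{F}\ell}
\newcommand{\wt}{\widetilde}
\newcommand{\too}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\St}{St}
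\DeclareMathOperator{\Iw}{Iw}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cind}{c-ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\BL}{BL}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\ulim}{ulim}
\DeclareMathOperator{\cont}{ct}
\DeclareMathOperator{\red}{red}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Pro}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem*{Main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Rem}[Lem]{Remark}

\title[Automorphic $\LI$-invariants for $PGL_n$]{Automorphic L-invariants for PGL(n) over totally real and CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F80; Secondary 11F70, 11F75, 11F85}

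\begin{document}

\begin{abstract}
Let $F$ be a totally real or CM field, let $n\geq 3$ and let $\pi$ be a cuspidal automorphic representation of $PGL_n$ over $F$ of trivial cohomological weight, which is Steinberg at a place $\p$.
We prove that Gehrmann's automorphic $\LI$-invariants of $\pi$ agree with the Fontaine--Mazur $\LI$-invariants of its Galois representation, for every simple root, every cohomological degree and every sign.
Nothing is assumed about the prime $\p$, about the other local components of $\pi$, about self-duality or about the Galois representation.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
An elliptic curve over $\Q$ with split multiplicative reduction at $p$ has an $\LI$-invariant, which governs the exceptional zero of its $p$-adic $L$-function.
It can be read off from the local Galois representation at $p$.
Darmon showed in \cite{Da} that it can also be read off from the cohomology of a $p$-arithmetic group.

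In \cite{Ge} Gehrmann extends the second description to higher rank.
Let $\pi$ be a cuspidal automorphic representation of trivial cohomological weight, which is Steinberg at a place $\p\mid p$ of the ground field $F$ and occurs in cohomology in the degrees $q,\ldots,q+\delta$.
To a simple root $i$, an integer $0\leq d\leq\delta$ and a sign character $\epsilon$ he attaches a subspace
$$\LI_i^{(d)}(\pi,\p)^\epsilon\subseteq\Hom_{\cont}(F_\p^\times,\Omega),$$
where $\Omega$ is a $p$-adic field of coefficients.
He makes three conjectures (see Sections 3.3, 3.4 and 5.1 of \cite{Ge}):
\begin{enumerate}[(i)]
\item this subspace is a hyperplane, which depends neither on $d$ nor on $\epsilon$,
\item it is compatible with solvable base change and
\item it is the Fontaine--Mazur $\LI$-invariant $\LI_i(\rho_{\pi,\p})$ of the $i$-th two-dimensional subquotient of the local Galois representation.
\end{enumerate}
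The following results are the closest to ours.
\begin{itemize}
\item Gehrmann deduces (iii) from a theorem of Ding (cf.~\cite{Di}) for certain representations of definite unitary groups with adequate residual image (see \cite{Ge}, Theorem 5.9).
He also reduces the independence of $d$ to a conjecture of Venkatesh.
\item Gehrmann and Rosso (see \cite{GR}) express the invariants through derivatives of Hecke eigenvalues when $\delta=0$.
They obtain (iii) for Hilbert modular forms and, under mild assumptions, for definite unitary groups.
\item Barrera Salazar, Graham and Williams treat $GL_3$ over $\Q$ in \cite{BGW1} and $GL_n$ over $\Q$ in \cite{BGW2}.
Their theorem for $GL_n$ assumes the non-abelian Leopoldt conjecture, that the Hida family of $\pi$ moves in the direction of the $i$-th root, that $p>2n$, that the residual representation is irreducible and decomposed generic, and that the $i$-th subquotient is non-split.
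\end{itemize}

The aim of this article is to prove the conjectures for $PGL_n$, $n\geq3$, over all totally real and CM fields, without any of these assumptions.

\begin{Main}
Let $F$ be totally real or CM and $n\geq3$.
Let $\pi$ be a cuspidal automorphic representation of $PGL_n$ over $F$, which is cohomological with respect to the trivial coefficient system and Steinberg at $\p$.
Then
$$\LI_i^{(d)}(\pi,\p)^\epsilon=\LI_i(\rho_{\pi,\p})$$
for all $1\leq i\leq n-1$, all $0\leq d\leq\delta$ and all sign characters $\epsilon$.
This space is a hyperplane, which does not contain $\ord_\p$.
\end{Main}

The proof covers most, but not all, cases with $n=2$ and $F$ a CM field (see Remark \ref{ranktwo}).
It says nothing about other number fields.

Let us sketch the argument.
As in \cite{GR} and \cite{BGW2}, both invariants are computed from tangent vectors to an ordinary family through $\pi$.
For $\delta>0$ the Hida family is not known to have enough tangent vectors.
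In Section \ref{Patching} we therefore enlarge it by Taylor--Wiles variables, following Calegari and Geraghty (cf.~\cite{CG}).
We patch at a point of characteristic zero, a technique due to Pan, Newton--Thorne and, for complexes, A'Campo--Hevesi--Thorne--Whitmore (see \cite{Pan}, \cite{NT} and \cite{AHTW2}).
Two obstacles remain.

First, one needs local-global compatibility on the patched family at every place above $p$.
The degree shifting method of \cite{ACC}, as refined in \cite{CN}, \cite{He} and \cite{AHTW1}, requires a CM field with many places above $p$, and we cannot change the field without knowing (ii).
In Section \ref{LGC} we modify the method.
We apply it to connecting homomorphisms rather than to cohomology classes, we combine the shifts coming from $\p$, from the other places above $p$ and from the units of $F$, and we use an odd unitary group when $\p$ is split over the totally real subfield.

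Second, the Taylor--Wiles method needs $\rho_\pi$ to have large image, whereas $\rho_\pi$ is not even known to be irreducible.
In Section \ref{Galois} we show that the locus of the patched family on which a local extension class vanishes has codimension at least two.
For this we use base change to make the reducible locus small, as in \cite{SW} and \cite{Th}.
On the other hand, the Steinberg condition forces that locus to be a divisor.
Hence it is empty, and the Main Theorem follows from a tangent space computation.

Like the construction of Galois representations for torsion classes in \cite{Sch}, the proof uses the endoscopic classification of \cite{Ar} and \cite{Mok}, which was completed in \cite{AGIKMS} and \cite{HD}.

\subsection*{Notations.}
We fix an isomorphism $\overline{\Q}_p\cong\C$ and a finite extension $\Omega$ of $\Q_p$ with ring of integers $R$, which we enlarge whenever convenient.
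We write $\Omega[\varepsilon]$ for the dual numbers.
The absolute Galois groups of $F$ and $F_v$ are denoted by $\Gamma_F$ and $\Gamma_v$, and $\omega$ is the cyclotomic character.
For $v\mid p$ we put $d_v=[F_v:\Q_p]$.
Frobenius elements are geometric and correspond to uniformizers.
A matrix is \emph{regular} if its eigenvalues are distinct, and \emph{very regular} if all its positive powers are regular.

\section{The setup}\label{Setup}
Let $F$, $n$, $\p$ and $\pi$ be as in the Main Theorem and put $G=PGL_n$.
Let $F^+$ be the maximal totally real subfield of $F$, $f$ its degree and $c$ the complex conjugation of $F$.
We have $\delta=f(\lceil n/2\rceil-1)$ if $F=F^+$.
Otherwise $\delta=f(n-1)$ and $q=fn(n-1)/2$.
We fix a character $\epsilon$ of $\pi_0(G_\infty)$.

Let $\mathcal{P}$ be the set of places above $p$ at which $\pi$ is Steinberg.
Let $K\subseteq G(\A^\infty)$ be an Iwahori subgroup at the places in $\mathcal{P}$ and the level of the newvector elsewhere, so that $(\pi^\infty)^K$ is a line.
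We fix a finite set $S$ of rational primes, which contains $p$, an odd prime different from $p$ and all primes at which $F$ or $\pi$ ramifies.
The set of places of $F$ above it is also denoted by $S$.

Let $T$ be the diagonal torus and let $B=T\NN$ and $\overline{B}=T\overline{\NN}$ be the upper and lower triangular Borel subgroups.
We write characters of $T_\p$ as $\xi=(\xi_1,\ldots,\xi_n)$ with $\prod\xi_j=1$, and $\II(\xi)$ for the unnormalized induction from $\overline{B}_\p$.
Let $\II_i\subseteq\II(1)$ be the induction of the trivial character from the lower parabolic subgroup with a $GL_2$-block in the positions $i,i+1$, and let $v_i$ be its generalized Steinberg quotient.
This fixes our numbering of the simple roots.

For a representation $V$ of $G_\p$ let $\Ah(K^\p,V;\Omega)$ be the space of functions from $G(\A^{\p,\infty})/K^\p$ to $\Hom(V,\Omega)$, and put
$$\HH^d_\pi(V)=\HH^d(G(F),\Ah(K^\p,V;\Omega(\epsilon)))[\pi].$$
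By \cite{Ge}, Proposition 3.6, $\HH^d_\pi(\St)$ is the $(\pi,\epsilon)$-part of the cohomology of level $K$, and
\begin{align}\label{betti}
\dim\HH^d_\pi(\St)=\binom{\delta}{d-q}.
\end{align}
If $\xi$ is a deformation of the trivial character to $\Omega[\varepsilon]$, the locally analytic induction of $\xi$ is a self-extension of that of $1$.
Push it out to the locally analytic Steinberg representation and pull it back to the smooth representation $\II_i$.
By Section 2.4 of \cite{Ge} the result descends to $v_i$ and depends only on the homomorphism $\lambda$ defined by $\xi_i/\xi_{i+1}=1+\lambda\varepsilon$.
Cup product with it is a map
$$c_i^{(d)}(\lambda)\colon\HH^d_\pi(\St)\too\HH^{d+1}_\pi(v_i),$$
and $\LI_i^{(d)}(\pi,\p)^\epsilon$ is the kernel of $\lambda\mapsto c_i^{(q+d)}(\lambda)$.
By \cite{Ge}, Proposition 3.14, we have
\begin{align}\label{ord}
\ord_\p\notin\LI_i^{(d)}(\pi,\p)^\epsilon.
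\end{align}

Let $\rho=\rho_\pi\colon\Gamma_F\to GL_n(\Omega)$ be the semi-simple representation of \cite{HLTT} and \cite{Sch}.
By \cite{JS}, Corollary 2.5, the eigenvalues $\alpha$ of a Frobenius at $v\notin S$ satisfy
\begin{align}\label{JS}
\mathcal{N}(v)^{(n-2)/2}<|\alpha|<\mathcal{N}(v)^{n/2}.
\end{align}
The main theorem of \cite{AHTW1} (applied after a quadratic base change if $F=F^+$) states that $\rho$ is de Rham with Hodge--Tate weights $0,\ldots,n-1$ and satisfies local-global compatibility at $p$ up to semi-simplification.
So the Newton and Hodge polygons agree at $\p$, and $\rho_{\pi,\p}=\rho|_{\Gamma_\p}$ is upper triangular with diagonal $1,\omega^{-1},\ldots,\omega^{1-n}$.
Its $(i,i+1)$-entry defines a class $\kappa_i(\rho)\in\HH^1(\Gamma_\p,\Omega(1))$, which a priori may vanish.
By definition $\LI_i(\rho_{\pi,\p})$ is the annihilator of $\kappa_i(\rho)$ under local Tate duality.

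\begin{Lem}\label{weights}
\begin{enumerate}[(a)]
\item For $0<a<n$ no summand of $\rho$ has the constituents $1,\ldots,\omega^{1-a}$ on $\Gamma_\p$.
\item There exists $\sigma_0\in\ker\omega$ such that $\rho(\sigma_0)$ is very regular.
\end{enumerate}
\end{Lem}
\begin{proof}
The determinant of a summand as in (a) comes from an algebraic Hecke character.
Its restriction to $\Gamma_\p$ shows that it has weight $a(a-1)$.
By \eqref{JS} the weight exceeds $a(n-2)$, a contradiction.

For (b) let $\mathbf{T}$ be a maximal torus of the Zariski closure of the image of $\rho\oplus\omega$.
The shape of $\rho_{\pi,\p}$ shows that $\mathbf{T}$ has a cocharacter on which $\omega$ has weight $1$ and the weights $\mu_1,\ldots,\mu_n$ of $\rho$ are distinct integers.
By Bogomolov's theorem (see \cite{Bo}) the Zariski closure of the image of $\ker\omega$ contains the identity component of the kernel of $\omega$ on $\mathbf{T}$.
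So if (b) fails, some $\mu_a-\mu_b$ with $a\neq b$ is a rational multiple of $\omega$, hence a non-zero integral multiple.
This contradicts \eqref{JS}.
\end{proof}

\begin{Rem}\label{regular}
Suppose that each of finitely many representations of open subgroups of a profinite group takes a very regular value on $\ker\omega$.
For a small open subgroup $\Gamma'$ the image of $\Gamma'\cap\ker\omega$ under their sum has connected Zariski closure.
Hence the elements of $\Gamma'\cap\ker\omega$ which are regular for all of them form an open and Zariski dense set.

Applying this to the conjugates of $\rho$ we fix a prime $\ell\notin S$, totally split in $F$, such that $\pi_v$ has a regular Satake parameter for all $v\mid\ell$.
By \eqref{JS} no ratio of two of its eigenvalues lies in $\ell^\Z$.
\end{Rem}

\section{Local considerations}
We collect three independent local results.

\subsection{A resolution of the principal series}
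Let $\Iw(h)=\overline{\NN}_hT_0\NN_0$ be the group of elements of $G(\OO_\p)$ that are upper triangular modulo $\p^h$.
We fix a uniformizer $\varpi$.
For $1\leq j<n$ let $U_j$ be the Hecke operator of $t_j=\mathrm{diag}(\varpi,\ldots,\varpi,1,\ldots,1)$, with $j$ entries $\varpi$.
The following is a smooth version of the resolution of Kohlhaase and Schraen (cf.~\cite{KS}).

\begin{Lem}\label{koszul}
Let $\xi$ be a smooth character of $T_\p$ with values in a ring $A$, and let $h$ be so large that $\xi|_{T_0}$ extends to $\Iw(h)$.
The Koszul complex of the operators $U_j-\xi(t_j)$ on $\cind_{\Iw(h)}^{G_\p}\xi$ is a resolution of $\II(\xi)$.
\end{Lem}
\begin{proof}
We may invert the $U_j$, since they are invertible on the Koszul homology.
Put $t=\prod t_j$ and $K_{a,b}=(t^a\overline{\NN}_ht^{-a})T_0(t^b\NN_0t^{-b})$ for $a\leq b$.
The localization is the direct limit of the $\cind_{K_{a,b}}^{G_\p}\xi$, with inclusions as transition maps in $b$ and traces in $a$.
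The limit over $b$ is the compact induction from $t^a\overline{\NN}_ht^{-a}T_0$.
A continuous section of $G_\p\to\overline{\NN}_\p T_0\backslash G_\p$ shows that the limit over $a$ is $\cind_{\overline{\NN}_\p T_0}^{G_\p}\xi$.
Here $U_j$ acts by left translation by $t_j$.
This module is free over $A[U_1^{\pm1},\ldots,U_{n-1}^{\pm1}]$, and its quotient by the $U_j-\xi(t_j)$ is $\II(\xi)$.
\end{proof}

\subsection{Local Galois representations}\label{LocalGalois}
Let $v\mid p$.
We call a representation of $\Gamma_v$ \emph{$\xi$-ordinary} if it is conjugate to an upper triangular one with diagonal $(\xi_j\omega^{1-j})_j$, and \emph{special} if in addition $\xi=1$.
The character $\xi$ will always be a deformation of $1$.
We fix an element $g$ of the Weil group of non-zero degree such that $\omega(g)$ has infinite order, and we always use a basis of eigenvectors of $g$.
The projectors $e_1,\ldots,e_n$ onto the eigenlines are polynomials in $g$.
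The $(i,i+1)$-entry gives a cocycle $\kappa_i$ for the character $\omega\xi_i/\xi_{i+1}$.
As it vanishes at $g$, it is zero if and only if its class is zero.

Let $\lambda_0=\ord_v,\lambda_1,\ldots,\lambda_{d_v}$ be a basis of $\Hom_{\cont}(F_v^\times,\Omega)$ with $\lambda_j(\varpi)=0$ for $j\geq1$.

\begin{Lem}\label{coordinates}
Let $A$ be a complete Noetherian local $\Omega$-algebra with residue field $\Omega$ and let $\chi=\exp(\sum_jw_j\lambda_j)$ with $w_j\in\m_A$.
There is an isomorphism
$$\HH^1(\Gamma_v,A(\omega\chi))\cong\Big\{(a_j)\in A^{d_v+1}\ \Big|\ \sum\nolimits_ja_jw_j=0\Big\},$$
which is functorial in $(A,\chi)$.
\end{Lem}
\begin{proof}
In the universal case $A=\Omega[[w_0,\ldots,w_{d_v}]]$ the minimal complex computing Galois cohomology has the form $A^{d_v+1}\to A$, in degrees $1$ and $2$.
The linear part of the differential is the Tate pairing.
So its entries generate $\m_A$, and after a change of basis they are the $w_j$.
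\end{proof}

A \emph{de Rham ideal} of $R[[\Gamma_v]]$ is the common annihilator of all representations which become semi-stable over a given finite extension and have Hodge--Tate weights in a given bounded interval.
A finite module killed by such an ideal is a subquotient of a lattice in such a representation.
So, by Liu's theorem (see \cite{Liu}), a finite-dimensional $\Omega$-representation killed by a de Rham ideal is de Rham.

Let $L\subseteq GL_n$ be a Levi subgroup with $k$ blocks and $H$ its normalizer.
Put $\h=\Lie L\cap\mathfrak{sl}_n$ and let $\n$ be the nilradical of a Borel subalgebra of $\h$.

\begin{Lem}\label{localdim}
Let $v$ be a finite place and $\varrho\colon\Gamma_v\to H(\Omega)$ a representation.
Let $\RR_v$ represent the $H$-valued lifts of $\varrho$ to Artinian $\Omega$-algebras, with fixed determinant and of the type listed below.
Put $\Delta_v=\dim\RR_v-\dim\h$.
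\begin{enumerate}[(a)]
\item For $v\nmid p$ and arbitrary lifts, $\Delta_v\leq0$.
\item For $v\mid p$ and de Rham lifts, $\Delta_v\leq d_v\dim\n$.
\item For $v\mid p$ and special lifts, $\Delta_v\leq d_v\dim\n-(k-1)$.
For $k=1$ and special lifts with $\kappa_i=0$, $\Delta_v\leq d_v\dim\n-2$.
\item Let $k=1$ and let $\varrho$ be special with all $\kappa_i\neq0$.
For ordinary lifts $\RR_v$ is a power series ring and $\Delta_v=d_v(\dim\n+n-1)$.
Every $\lambda$ annihilating $\kappa_i$ is the derivative of $\xi_i/\xi_{i+1}$ along a tangent vector of $\RR_v$.
\end{enumerate}
\end{Lem}
\begin{proof}
For (a) and (b) see \cite{BG}, Theorem A.
Unramified twists show that fixing the determinant lowers the dimension by one.

A special representation has connected Zariski closure, so it takes values in $L$.
The conjugacy class of $\varrho(g)$ has dimension $\dim\h-(n-1)$, and the special lifts with given value at $g$ have tangent space $\HH^1(\Gamma_v,\n)$.
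The dimension of $\HH^1(\Gamma_v,\Omega(j))$ is $d_v+1$ for $j=1$ and $d_v$ for $j\geq2$.
At most $n-k$ pairs $(i,i+1)$ lie in a common block.
This gives the first bound in (c).
For the second one omit the $(i,i+1)$-entry from $\n$.

In (d) let $\mathfrak{b}=\mathfrak{t}\oplus\n$ be the Borel subalgebra of $\mathfrak{sl}_n$.
The boundary map
$$\HH^1(\Gamma_v,\mathfrak{t})\too\HH^2(\Gamma_v,\n)=\HH^2(\Gamma_v,\Omega(1))^{n-1}$$
sends $(\mu_j)$ to $((\mu_i-\mu_{i+1})\cup\kappa_i)_i$, up to sign.
It is surjective, so $\HH^2(\Gamma_v,\mathfrak{b})=0$.
The claims follow from this description and the Euler characteristic formula.
\end{proof}

\subsection{Constant terms on the stack of bundles}
Let $\mathbf{G}$ be a split reductive group over $\Q_\ell$ with simply connected derived group and Borel subgroup $\mathbf{B}=\mathbf{T}\mathbf{N}$.
Let $\Fl$ be the flag variety of a minuscule cocharacter $\mu$ over $\C_\ell$ and $\BL\colon\Fl\to\Bun_{\mathbf{G}}$ the map given by modification of the trivial bundle on the Fargues--Fontaine curve.
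We use the six functors of \cite{FS} and \cite{GHW}.
The proof of the next lemma is a simple case of the functional equation of geometric Eisenstein series (cf.~\cite{Ham} and \cite{HL}).

\begin{Lem}\label{bun}
There exists a product of elements $\alpha^\vee(\ell)-\ell^k$, with coroots $\alpha^\vee$ and $k\in\Z$, which kills the Jacquet module of $\HH^\ast(\Fl,\BL^\ast\mathcal{F})$ for every $m$ and every bounded complex $\mathcal{F}$ of $R/p^m$-sheaves on $\Bun_{\mathbf{G}}$ that vanishes at the ordinary bundle $\OO(\mu)$.
\end{Lem}
\begin{proof}
Call a family of complexes of $\mathbf{T}(\Q_\ell)$-modules negligible if one such product kills all their cohomology groups.
This property is stable under cones, under the Weyl group and under twists by absolute values of roots.

For a Weyl conjugate $\nu$ of $\mu$ let $\mathcal{B}_\nu$ be the stack of $\mathbf{B}$-bundles together with an isomorphism of the associated $\mathbf{T}$-bundle with $\OO(\nu)$.
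The group $\mathbf{T}(\Q_\ell)$ acts on $\CT_\nu=R\Gamma_c(\mathcal{B}_\nu,\mathcal{F})$.
The Jacquet module is filtered by the compactly supported cohomology of the stacks $[C_\nu/\mathbf{N}(\Q_\ell)]$, where $C_\nu\subseteq\Fl$ is the Bruhat cell on which the modified $\mathbf{B}$-bundle has degree $\nu$.
A $\mathbf{B}$-bundle with trivial $\mathbf{T}$-bundle is locally trivial.
So the fibres of $[C_\nu/\mathbf{N}(\Q_\ell)]\to\mathcal{B}_\nu$ are Bruhat cells of inverse modifications, i.e.~affine spaces.
Thus it suffices to show that each $\CT_\nu$ is negligible.

If $\nu$ is dominant, every geometric point of $\mathcal{B}_\nu$ is a split bundle and $\CT_\nu=0$.
Otherwise choose a simple root $\alpha$ with $\langle\alpha,\nu\rangle=-1$.
The Levi subgroup of the parabolic subgroup $\mathbf{P}_\alpha$ is the product of $GL_2$ and a torus.
So, up to a twist, a point of $\mathcal{B}_\nu$ yields an extension $0\to\OO\to\mathcal{E}\to\OO(1)\to0$.

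On the open locus where $\mathcal{E}$ is stable, consider the map which only remembers the $\mathbf{P}_\alpha$-bundle and the rigidification of its abelianization.
Its fibres are the spaces of non-zero sections of $\OO(1/2)$, i.e.~punctured perfectoid open discs, and $\alpha^\vee(\ell)$ acts along the fibres by multiplication with $\ell^{\pm1}$.
The compactly supported cohomology of a fibre consists of two lines, on which this element acts by powers of $\ell$.
So this locus contributes a negligible complex.

On the closed complement the Harder--Narasimhan filtration of $\mathcal{E}$ splits the extension and defines a map to $\mathcal{B}_{s_\alpha\nu}$.
This map is a torsor under the space of sections of $\OO(1)$, a perfectoid open disc.
So this locus contributes a shift and twist of $\CT_{s_\alpha\nu}$, with the action conjugated by $s_\alpha$.
We conclude by induction on the distance of $\nu$ from the dominant chamber.
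\end{proof}

\section{Patched cohomology}\label{Patching}

\subsection{The patched complex}\label{Complex}
We fix a non-principal ultrafilter on the positive integers $N$.
Limits in $N$ and the words ``almost all'' refer to it.
Given $R$-modules $A_{N,m}$ with maps $A_{N,m+1}\to A_{N,m}$, defined for each $m$ for almost all $N$, we put
$$\ulim A_{N,m}=\varinjlim_{(m_N)}\Big(\prod\nolimits^{\mathrm{ultra}}_NA_{N,m_N}\Big)[1/p].$$
Here the product is the ultraproduct and the limit runs over ever slower sequences with $\lim m_N=\infty$.
This functor is exact, and $\ulim A/p^m=A[1/p]$ for a finitely generated $R$-module $A$.

\begin{Def}
A \emph{Taylor--Wiles datum} $Q$ is a finite set of termwise distinct sequences $(l_N)$ of primes, totally split in $F$, which tend to $1$ in $\Z_p$.
For each sequence of places $\q=(\q_N)$ above $(l_N)$ we require that the limit of the Frobenius elements is regular under $\rho$, and we order its eigenvalues.
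We write $\q\in Q$ and let $r$ be the number of these $\q$.
\end{Def}

Let $K_N$ be obtained from $K$ by taking $\Iw(N)$ at $\p$ and Iwahori subgroups at the $\q_N$.
Generators of the $k(\q_N)^\times$ give surjections from $\Z_p^{n-1}$ onto the $p$-parts of the groups $T(k(\q_N))$.
Put $\mathcal{T}=T_0\times\Z_p^{r(n-1)}$ and let $(\Lambda,\m)$ be the completion of $R[[\mathcal{T}]][1/p]$ at the trivial character.
It is a power series ring of dimension $(d_\p+r)(n-1)$.
We denote by $\theta_{\q,1},\ldots,\theta_{\q,n}\in\Lambda^\times$ the components of the tautological character at $\q$, evaluated at the generator.

Let $\Hec_N$ be the $R$-algebra generated by the spherical Hecke operators outside $S$ and $Q$ and by the $U$-operators at $\p$ and at the $\q_N$.
The chosen orderings single out an eigenvector in $\pi$, on which $U_j=1$.
The limit of its eigenvalues is a homomorphism $x\colon\prod_N\Hec_N\to R$.

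Let $V$ be a $\Lambda$-module of finite length and $V^\circ$ a $\mathcal{T}$-stable lattice.
Then $V^\circ/p^m$ is a $K_N$-module for almost all $N$.
Let $\Ah(K_N;V^\circ/p^m)$ be the space of functions $\varphi$ on $G(\A^\infty)$ with $\varphi(yk)=k\varphi(y)$ for $k\in K_N$.
We put
$$C(V)=\big(\ulim C^\bullet(G(F),\Ah(K_N;V^\circ/p^m)(\epsilon))\big)_{\ker x}.$$
This is an exact $\Lambda$-linear functor of $V$.
Therefore,
$$M=M_Q=\varprojlim_kC(\Lambda/\m^k)$$
is a complex of flat, complete $\Lambda$-modules with $M\otimes_\Lambda V=C(V)$ (cf.~\cite{Pan}, Lemma 4.4.3).
The Hecke operators act on the complex itself.
Let $\Lambda_0$ be the largest quotient of $\Lambda$ in which $T_0$ becomes trivial.

\begin{Pro}\label{patched}
\begin{enumerate}[(a)]
\item The complex $M$ is perfect and $\HH^d(M\otimes\Omega)=\HH^d_\pi(\St)$.
\item For $Q\subseteq Q'$ the map $M_Q\to M_{Q'}\otimes\Lambda_Q$ is a quasi-isomorphism.
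\item The $\Lambda$-module $\HH^\ast(M)$ is torsion.
\item In the derived category each $U_j$ is the identity of $M\otimes\Lambda_0$.
\end{enumerate}
\end{Pro}
\begin{proof}
Restriction from $\Iw(1)$ to $\Iw(N)$ has kernel and cokernel killed by a power of $\prod U_j$, so it becomes an isomorphism at $x$.
Since $l_N\to1$, Bernstein's presentation gives an action of $\Omega[X_\ast(T)\rtimes S_n]$ on the $\ulim$ of the cohomology of Iwahori level at $\q$.
Its $S_n$-invariants are the cohomology of hyperspecial level.
On the $\pi$-part the centre acts through a free $S_n$-orbit of characters of $X_\ast(T)$.
By Galois descent the localization at one of them is isomorphic to the invariants.
This computes $\HH^d(M\otimes\Omega)$.
Now (a) and (b) follow from Nakayama's lemma for complete complexes.

By \cite{Fr} and strong multiplicity one the eigenvalues of $\pi$ do not occur in the cohomology of the boundary.
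So the same argument shows that
\begin{align}\label{compact}
\text{$\HH^\ast(C(V))$ is unchanged if we use cohomology with compact support.}
\end{align}
Suppose that (c) fails.
By (b) the complex $M_\emptyset$, which is the completion of Hida's ordinary complex at $x$, has full support.
As the boundary cohomology vanishes near $x$, a Zariski dense set of dominant algebraic weights of $T_0$ then carries non-zero interior cohomology.
Such weights are conjugate self-dual by \cite{BW}, II.6.12, and since $\delta>0$ this is a proper closed condition.
This is a contradiction.

For (d) let $M'$ be constructed over $\Lambda_0$ with level $\Iw(1)$ at $\p$, localizing only for the operators away from $\p$.
It is quasi-isomorphic to $M\otimes\Lambda_0$ by Nakayama's lemma, and the Iwahori--Hecke algebra at $\p$ acts on it.
For a simple affine reflection $s$ the operator $T_s+1$ factors through the analogous complex of parahoric level.
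That complex is acyclic, because $\pi_\p$ is Steinberg.
So $T_s=-1$ in the derived category and hence $U_j^{2n}=1$.
As $U_j-1$ is topologically nilpotent, we get $U_j=1$.
\end{proof}

If we shrink $K$ at places in $S$ other than $\p$, all this remains true, except that the dimensions in (a) are multiplied by a constant.
The original complex is a direct summand of the new one.

\subsection{The patched Hecke algebra}
Let $\T\subseteq\End_{D(\Lambda)}(M)$ be the $\Lambda$-algebra generated by the $U_j$ and by all sequences of spherical operators.
It is finite over $\Lambda$ and local, with closed point $x$.
We put $Z=\Spec\T^{\red}$.
The tautological character of $T_0$ extends to $\xi\colon T_\p\to\T^\times$ with $\xi(t_j)=U_j$.
Write
$$\xi_i/\xi_{i+1}=\exp\Big(\sum\nolimits_{j=0}^{d_\p}w_{ij}\lambda_j\Big).$$
The $d_\p(n-1)$ elements $w=(w_{ij})_{j\geq1}$ come from $\Lambda$, and $\Lambda_0=\Lambda/(w)$.
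Let $Z_0\subseteq Z$ be the reduced zero locus of $w$.
It is the support of $M'$, so it does not depend on the choice of $\p\in\mathcal{P}$.
For an irreducible closed $W\subseteq Z_0$ we define the \emph{excess}
$$\exc(W)=\dim W-r(n-1)+\delta.$$

\begin{Lem}\label{lower}
\begin{enumerate}[(a)]
\item Each irreducible component of $Z$ has dimension at least $\dim\Lambda-\delta$, and each irreducible component of $Z_0$ has non-negative excess.
\item For each $i$ there is a homogeneous polynomial $P_i$ over $\Lambda$, monic in the first variable, with $P_i(w_{i0},w)=0$.
In particular, $\xi=1$ on $Z_0$.
\end{enumerate}
\end{Lem}
\begin{proof}
By \eqref{betti} we may represent $M$ by a complex of finite free modules in the degrees $[q,q+\delta]$.
So (a) follows from \cite{CG}, Lemma 6.2, applied at the generic point of the component (cf.~Newton's appendix to \cite{Han}).
By Proposition \ref{patched} (d) the endomorphism $w_{i0}$ is null-homotopic modulo $(w)$.
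Lifting the homotopy we represent it by matrices with entries in $(w)$, and the Cayley--Hamilton theorem gives (b).
\end{proof}

Let $F'$ be a finite Galois extension of $\Q$, unramified outside $S$, which contains $F(\zeta_p)$ and trivializes $\bar\rho$.
Let $\Pi_N^\Q$ be the Galois group over $\Q$ of the maximal pro-$p$ extension of $F'$ unramified outside $S$, $\infty$ and the $l_N$.
These groups have a bounded number of generators.
We define $\Pi^\Q$ as the inverse limit over $m$ of the ultraproducts of their quotients by the $m$-th term of the Frattini series of the subgroup fixing $F'$.
It is a finitely generated profinite group, in which every sequence of elements of $\Gamma_\Q$ has a limit.
Let $\Pi=\Pi_Q$ be the subgroup fixing $F$.
It receives maps from the $\Gamma_v$, and it contains a decomposition group $\Pi_\q$ for each $\q\in Q$.
The latter is abelian since $l_N\to1$.

\begin{Pro}\label{pseudo}
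There are a complete Noetherian local $R$-algebra $\RR\subseteq\T^{\red}$ and a continuous $n$-dimensional pseudocharacter $\tau\colon\Pi\to\RR$ with determinant $\omega^{-n(n-1)/2}$, such that the characteristic polynomial of a limit of Frobenius elements is the sequence of their Hecke polynomials.
The ring $\RR$ is topologically generated by the coefficients of these polynomials and contains all sequences of spherical operators.
\end{Pro}
\begin{proof}
Present the Galois groups at level $N$ as quotients of a single finitely generated group.
Then their universal pseudodeformation rings $\RR_N$ of $\bar\rho$ are quotients of a single power series ring $R[[X]]$, in which $\rho$ is the point $X=0$.

We may assume that $K$ is neat.
Pullback to the locally symmetric space of $GL_n$ is injective up to torsion bounded independently of $N$ and of the coefficients (see the end of the proof of Lemma \ref{boundary}).
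Consider the spherical Hecke algebra of the $\bar\rho$-part of its cohomology, with finitely many coefficient systems $V^\circ/p^m$.
By \cite{Sch}, Theorem 5.4.1, and the Hochschild--Serre spectral sequence this algebra is a quotient of $\RR_N$, up to an ideal of bounded nilpotence degree.
Letting the set of coefficient systems grow with $N$ we obtain a map $\prod_NR[[X]]\to\T^{\red}$, which sends $X$ into the maximal ideal.
Taylor expansion shows that, modulo each power of the maximal ideal, it factors through $\lim\colon\prod_NR[[X]]\to R[[X]]$.
We let $\RR$ be its image and $\tau$ the limit of the universal pseudocharacters.
\end{proof}

For $z\in Z$ let $\rho_z$ be the semi-simple representation with trace $\tau$ over an algebraic closure of the residue field.
We write $\rho_W$ if $z$ is the generic point of $W$.
By Propositions \ref{patched} (b) and \ref{pseudo}, for $Q\subseteq Q'$ the space $Z_Q$ is the reduced locus in $Z_{Q'}$ on which the new variables vanish.

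\section{Local-global compatibility}\label{LGC}
This section is devoted to the following theorem.

\begin{Thm}\label{lgc}
Let $z$ be a point of $Z$.
\begin{enumerate}[(a)]
\item The representation $\rho_z|_{\Gamma_\p}$ is $\xi$-ordinary.
\item For $v\mid p$, $v\neq\p$, the representation $\rho_z|_{\Gamma_v}$ is killed by a de Rham ideal.
\item Each $\theta_{\q,j}(z)$ is an eigenvalue of $\rho_z(\gamma)$ for some $\q'\in Q$ and $\gamma\in\Pi_{\q'}$.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{surjective}
For every irreducible closed $W\subseteq Z$ the completion of $\RR[1/p]$ at $x$ surjects onto $\OO(W)$.
\end{Cor}
\begin{proof}
The element $g$ and the Frobenius elements of the $\Pi_{\q'}$ are regular at $x$.
So their eigenprojectors $e$ are defined over the completion.
By (a) and (c) the values of the $\xi_j\omega^{1-j}$ and the $\theta_{\q,j}$ have the form $\tau(e\gamma)$.
\end{proof}

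In the proof of the theorem we are free to shrink $K$ at the places in $S$ other than $\p$.
We write $X_N$ for the locally symmetric space of $G$ of level $K_N$.

\subsection{Shimura varieties}
Let $\p^+$ be the place of $F^+$ below $\p$ and put $e=[F^+_{\p^+}:\Q_p]$.
We use the following quasi-split group $\wt{G}$ over $F^+$.
$$
\begin{array}{ll|c|c|c|c}
&&\wt{G}&\wt{n}&u&D\\ \hline
\text{(A)}&F=F^+&Sp_{2n}&2n+1&n(n+1)/2&fu\\
\text{(B)}&F\neq F^+,\ \p=\p^c&U(n,n)&2n&n^2&fu\\
\text{(C)}&F\neq F^+,\ \p\neq\p^c&U(n+1,n)&2n+1&n^2+2n&fn(n+1)
\end{array}
$$
Here $\wt{n}$ is the dimension of the standard representation of the dual group and $D$ is the complex dimension of the locally symmetric spaces $\wt{X}$ of $\wt{G}$.
Let $P=L_P\NN_P$ be the stabilizer of a maximal isotropic subspace.
We have $\dim\NN_P=u$, and $L_P$ is $\mathrm{Res}_{F/F^+}GL_n$, times $U(1)$ in case (C).

Let $L'$ be the centralizer in $L_P(F^+_{\p^+})$ of the diagonal torus of $GL_n(F_\p)$.
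It is a torus $T'$ in cases (A) and (B), and the product of a torus $T'$ and $GL_n(F_{\p^c})$ in case (C).
We choose a parabolic subgroup $P'=L'\NN'$ of $\wt{G}(F^+_{\p^+})$ which meets $GL_n(F_\p)$ in the upper triangular matrices.
Let $s(P')$ be the dimension of $\NN_P\cap\NN'$ and $\beta$ the determinant of the action of $L'$ on its Lie algebra.
We write $\omega^{\beta}$ for the composition of $\beta$ with the cyclotomic character.

We consider neat levels, decomposed with respect to $P$, of the following shape.
They are fixed at the places in $S$ other than $\p^+$, and Iwahori above the $l_N$.
At $\p^+$ they are $\overline{\NN}{}'_hL'_0\NN'_0$ with $h$ large, where $L'_0$ is the maximal compact subgroup $T'_0$ of $T'$, times a fixed subgroup of $GL_n(\OO_{\p^c})$ in case (C).
At finitely many auxiliary places prime to $\ell$ they consist of the elements lying in $P$ modulo a power of the prime.
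Elsewhere they are hyperspecial.

Let $\wt{\mathcal{T}}$ be the product of $T'_0$, of the finite tori above the $l_N$ and of the finite quotients given by the determinant of the $GL_n$-block at the auxiliary places.
A coefficient system is \emph{admissible} if it is the twist by $\omega^{-\beta}|_{L'_0}$ of a finite $R[[\wt{\mathcal{T}}]]$-module.
Let $\wt\Hec$ be generated by $\wt{\mathcal{T}}$, by the spherical operators at the places split in $F$ and by the operators at $\p^+$ of the central elements of $L'$ that contract $\NN'_0$.
The superscript $\ord$ denotes the summand on which the latter are invertible.
It does not depend on $h$, and the centre of $L'$ acts on it through a character $\wt\xi$ with values in the Hecke algebra.

The next result is proved for $U(n,n)$ in \cite{AHTW1}, building on \cite{CS} and \cite{Ko}.

\begin{Pro}\label{vanishing}
There is a spherical Hecke operator $\Theta$ at $\ell$, which kills $\HH^i(\wt{X},V)$ for $i<D$ and $\HH^i_c(\wt{X},V)$ for $i>D$, for all levels as above and all admissible $V$.
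It does not vanish at a Satake parameter on which no root takes a value in $\ell^\Z$.
\end{Pro}
\begin{proof}
The space $\wt{X}$ is open and closed in a PEL Shimura variety of type A or C, whose group is split at $\ell$.
We use Mantovan's formula in the form of \cite{HL}, Theorem 1.13 (see also Section 2 of \cite{AHTW1}).
It states that the compactly supported cohomology with coefficients in $R/p^m$ and infinite level at $\ell$ has an equivariant filtration indexed by the Newton strata $\Fl^b$.
The graded pieces are $R\Gamma_c(\Fl^b,\BL^\ast V_b)$, where $V_b$ is the partially compactly supported cohomology of an Igusa variety and lies in degrees at most $D$.
The ordinary stratum is a profinite set, so it does not contribute above degree $D$.
Lemma \ref{bun} applies to the other strata.

Thus a fixed product as in that lemma kills the Jacquet module of $\HH^i_c$ for $i>D$.
The product of its conjugates under the dot action of the Weyl group is the Satake transform of a spherical operator.
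Spherical vectors inject into the Jacquet module, and the kernel of pullback from hyperspecial level is killed by the order of the finite reductive group.
This treats $\HH^i_c$ with constant coefficients.
Poincar\'e duality, the Hochschild--Serre spectral sequence and Poincar\'e duality again give the general case.
\end{proof}

We fix an algebraic character $\chi_0$ of $T'$ such that the algebraic part of $\chi_0\omega^{-\beta}$ is dominant for $P'$.
Let $\chi$ be a character of $\wt{\mathcal{T}}$ of finite order.
By Hida theory (cf.~\cite{ACC}, Section 5.2, and \cite{CN}, Section 2.2) the ordinary cohomology with coefficients in $\chi\chi_0\omega^{-\beta}$ is the ordinary cohomology of an algebraic local system with nebentypus $\chi$.
A \emph{classical point} is a character of $\wt\Hec$ occurring in its interior part after inverting $p$.

A classical point comes from the discrete spectrum.
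We transfer it to $GL_{\wt{n}}$ by \cite{Ar} and \cite{Mok}.
Semi-simplified local parameters are constant on Arthur packets and compatible with parabolic induction (see \cite{Moe} and Section 7 of \cite{DHKM}).
By \cite{BLGGT}, Theorem 2.1.1, and \cite{Ca} we obtain a de Rham representation $\wt\rho\colon\Gamma_F\to GL_{\wt{n}}(\overline{\Q}_p)$, whose Hodge--Tate weights are given by the weight and whose semi-simplified Weil--Deligne representations are given by the cuspidal supports.
It has the following properties.
\begin{enumerate}[(P1)]
\item The group $\Gamma_\p$ preserves a flag of the type dual to $P'$.
On a graded line in position $k$ it acts by the corresponding component of $\wt\xi$ times $\omega^{1-k}$.
In case (C) the remaining graded piece, of dimension $n$, is killed by a fixed de Rham ideal.
\item For $v\mid p$ not above $\p^+$ the restriction to $\Gamma_v$ is killed by a fixed de Rham ideal.
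\item The components of $\chi$ at $\q_N$ occur in the restriction to inertia at $\q_N$.
\end{enumerate}
Here ``fixed'' means independent of $N$, $h$, $\chi$ and the auxiliary places.
Indeed, the relevant weights and levels are fixed, and only finitely many Bernstein components have vectors of a given level.
The flag exists because ordinarity forces the Newton and Hodge polygons to meet at the corresponding vertices (cf.~\cite{Th}, Theorem 2.4, and \cite{He}).

Let $\partial\wt{X}$ be the Borel--Serre boundary.

\begin{Pro}\label{bockstein}
There is an integer $b$, depending only on $\wt{G}$, with the following property.
For every exact sequence $0\to V'\to V\to V''\to0$ of admissible coefficient systems there is a finite set of classical points, with common kernel $J\subseteq\wt\Hec$, such that $\Theta^4J^b$ kills the image of the connecting map
$$\HH^{D-1}(\partial\wt{X},V'')^{\ord}\too\HH^D(\partial\wt{X},V')^{\ord}.$$
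\end{Pro}
\begin{proof}
All cohomology in this proof is ordinary.
The kernels of the characters $\chi\chi_0$ of $R[[\wt{\mathcal{T}}]]$ have intersection zero.
By compactness every open ideal contains the intersection of finitely many of them.
So $V$ is a quotient of a lattice $\mathcal{V}$ in a finite sum of characters $\chi\chi_0\omega^{-\beta}$.
We take the classical points belonging to these characters.

Interior cohomology in characteristic zero is semi-simple, and Jacquet modules of irreducible representations have bounded length.
Hence $J^b$ maps the interior cohomology $\HH^D_!(\wt{X},\mathcal{V})$ into the torsion of $\HH^D(\wt{X},\mathcal{V})$.
That torsion is a quotient of $\HH^{D-1}(\wt{X},\mathcal{V}/p^m)$ for large $m$, so it is killed by $\Theta$.
The cokernel of $\HH^D_c(\wt{X},\mathcal{V})\to\HH^D_c(\wt{X},V)$ is killed by $\Theta$ as well.
Therefore $\Theta^2J^b$ kills $\HH^D_!(\wt{X},V)$.

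Let $\varphi$ lie in the image of the connecting map.
Then $\Theta\varphi$ lifts to a class $\varphi'\in\HH^D(\wt{X},V')$.
The image of $\varphi'$ in $\HH^D(\wt{X},V)$ vanishes on the boundary, so it is interior.
Thus $\Theta^2J^b\varphi'$ comes from $\HH^{D-1}(\wt{X},V'')$, which is killed by $\Theta$.
\end{proof}

\subsection{Shifting the degree}
We now move a given connecting map for $G$ into the middle degree of $\partial\wt{X}$.

\begin{Lem}\label{count}
For $q<i\leq q+\delta$ there exist $P'$ and integers $0\leq a\leq f-e$ and $0\leq j\leq f-1$ such that
$$D-i=e\,s(P')+ua+j.$$
\end{Lem}
\begin{proof}
In case (A) the values of $s(P')$ are the sums of subsets of $\{1,\ldots,n\}$.
In case (C) the group $P'$ is an ordering of $n$ lines, whose relative order is given, one further line and one block of size $n$.
If $k$ of the $n$ lines precede the block, moving the further line gives the values $(n+1)k,\ldots,(n+1)k+n$.
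In both cases $s(P')$ takes all values in $[0,u]$.
So the right hand side takes all values in $[0,fu]$, and this interval contains $D-i$.

In case (B) the values are the sums of subsets of $\{1,3,\ldots,2n-1\}$, i.e.~all integers in $[0,u]$ except $2$ and $u-2$.
If $2e\leq f$, then $j$ fills the two gaps.
Otherwise note that $3f\leq D-i\leq fu-3f$, because $n\geq3$.
For fixed $a$ we obtain the interval $ua+[3e,eu-3e+f-1]$, which suffices if $e=f$.
If $2\leq e<f$, these intervals have at least $2(u-6)+3\geq u$ elements, so together they cover $[3e,fu-3e]$.
\end{proof}

We fix $i$ and such $P'$, $a$ and $j$.
Choose $a$ embeddings $F^+\to\overline{\Q}_p$ that do not induce $\p^+$.
Let $\nu$ be the product, over these embeddings, of the determinant of $L_P$ on $\Lie\NN_P$.
It factors through the determinant of $GL_n$.
We fix characters $\psi_v\colon F_v^\times\to R^\times$ for $v\in S$ and $v\mid\ell$, all of them squares, as follows.
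At the places above $p$ but not above $\p^+$ we require that $\psi_v\circ\det$ agrees with $\nu$ on the level subgroup, which we shrink if necessary.
Above $\p^+$ and $\ell$ they are unramified and general, in a sense made precise below.
The others are trivial.

By the Grunwald--Wang theorem there are characters
$$\psi_N\colon F^\times\backslash\A^\times\too(R/p^N)^\times$$
with these local components, which are unramified above the $l_N$.
After multiplying by a fixed quadratic character we may assume that $\psi_N\circ\det$ induces $\epsilon$ at infinity.
We take the remaining ramified places of $\psi_N$ as auxiliary places.
For a coefficient system $V$ on $X_N$ as in Section \ref{Complex}, killed by $p^N$, let $\wt{V}$ be the admissible coefficient system obtained by inflation and twisting by $\omega^{-\beta}$ and, at the auxiliary places, by $\psi_N$.

We let $\wt\Hec$ act on the ordinary cohomology of $X_N$ through a map $\Sat$.
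On spherical operators it is the unnormalized Satake transform for $P$, twisted by $\psi_N$.
It sends $\wt\xi$ to $\xi\cdot(\psi_N\circ\det)\cdot\omega^{-\beta}$, and $\wt{\mathcal{T}}$ acts through the coefficients.

\begin{Lem}\label{boundary}
There is an integer $C\neq0$, independent of $N$ and of the exact sequence $0\to V'\to V\to V''\to0$, with the following property.
If $\Phi\in\wt\Hec$ kills the image of $\HH^{D-1}(\partial\wt{X},\wt{V}'')^{\ord}\to\HH^D(\partial\wt{X},\wt{V}')^{\ord}$, then $C\cdot\Sat(\Phi)$ kills the image of
$$\HH^{i-1}_c(X_N,V''(\epsilon))^{\ord}\too\HH^i(X_N,V'(\epsilon))^{\ord}.$$
\end{Lem}
\begin{proof}
The stratum of $P$ is open in $\partial\wt{X}$.
So $\Phi$ kills the image of the connecting map from its compactly supported cohomology to its cohomology.
The stratum is a disjoint union indexed by double cosets at the bad places, and the connecting map respects this decomposition.
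Let $X^P$ be the piece of the trivial double coset.

Only the operators at $\p^+$ mix the pieces.
Write $K'$ for the level at $\p^+$.
For a contracting element $t$ we have $K'tK'=\NN'_0tK'$, and the Iwahori decomposition gives $\NN'\cap PK'=(\NN'\cap P)\NN'_0$.
So both $P\NN'K'$ and $P\NN'K'\setminus PK'$ are stable under right multiplication by $K'tK'$.
Hence the cohomology of $X^P$ is a subquotient as a Hecke module, on which $t$ acts by its Hecke operator for the group $P$.
We may therefore replace the stratum by $X^P$.

The space $X^P$ is a nilmanifold bundle over the locally symmetric space of $L_P$.
The derived direct image of the constant sheaf is given by the continuous cohomology of the level subgroup of $\NN_P(F^+\otimes\Q_p)$.
This is the tensor product of a factor at $\p^+$ and a factor at the other places above $p$.

At $\p^+$ a strictly contracting $t$ acts by restriction to a smaller lattice in the directions of $\NN_P\cap\overline{\NN}{}'$ and by corestriction in the directions of $\NN_P\cap\NN'$.
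Restriction is nilpotent in positive degree.
Corestriction is nilpotent below the top degree and bijective in it.
(In case (C) filter $\NN_P$ by its centre.)
So the ordinary part of the first factor is a line in degree $e\,s(P')$, on which $L'$ acts by $\omega^{-\beta}$ (cf.~\cite{ACC}, Section 5.3).

In the second factor consider the top exterior power of the dual Lie algebra at the chosen $a$ embeddings.
It spans a copy of $\nu^{-1}$ in degree $ua$.
Cup product with the analogous class for the remaining embeddings, followed by projection to the top degree, splits it off the complex up to a fixed power of $p$.
Multiplication by $\psi_N\circ\det$ removes $\nu$ and the twist at the auxiliary places, and introduces $\epsilon$.

Finally, the locally symmetric space of $L_P$ is a bundle over $X_N$, whose fibre is a fixed finite union of tori of dimension $f-1$.
Choose translation invariant integral classes of degrees $j$ and $f-1-j$ on the space of $GL_1$ with non-zero product, and pull them back by the determinant.
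Cup product with the first one, and cup product with the second one followed by integration along the fibres, are Hecke-equivariant.
Their composition is multiplication by a fixed non-zero integer.

Altogether, up to a fixed integer, $\HH^\ast(X_N,V(\epsilon))^{\ord}$ is a direct summand of $\HH^{\ast+D-i}(X^P,\wt{V})^{\ord}$.
All maps used are compatible with compact supports and with connecting maps.
\end{proof}

\subsection{Proof of Theorem \ref{lgc}}
The point $z$ lies in the support of some $\HH^i(M)$.
Since $\HH^q(M)$ is a torsion submodule of a free module, it vanishes, and $q<i\leq q+\delta$.
We make the above choices for this $i$.
Let $\psi=\omega^{n-\wt{n}}\lim\psi_N$, a character of $\prod_N\Gamma_F$, and consider the representation
$$\wt\rho_z=\rho_z\psi\ \oplus\ (\rho_z\psi)^{c,\vee}\omega^{1-\wt{n}}\ \oplus\ \omega^{-n}$$
of that group, where the last summand is omitted in case (B).
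It is the representation matching $\Sat$.
We choose the general characters $\psi_v$ such that $\Sat(\Theta)$ does not vanish at $x$ and such that no two summands of $\wt\rho_x(g)$ have a common eigenvalue.
The former is possible by Remark \ref{regular}.

Let $\Phi$ be a polynomial over $R$ in finitely many values of $\wt\xi$, values of the tame characters at $Q$ and traces of words in elements of $\prod_N\Gamma_F$ and of the $R[[\Gamma_v]]$.
Suppose that, for every $N$, it vanishes at all classical points.
We claim that it vanishes for $\wt\rho_z$ and the images of these characters under $\Sat$.

By Proposition \ref{patched} (c) some $0\neq y\in\Lambda$ kills $\HH^\ast(M)$.
Consider the sequences
\begin{align}\label{ses}
0\too\Lambda/(\m^k:y)\xrightarrow{\ y\ }\Lambda/\m^k\too\Lambda/(\m^k,y)\too0.
\end{align}
For given $N$ apply Proposition \ref{bockstein} to the reductions modulo $p^m$ of lattices in these sequences, for all $k,m\leq N$ for which they are defined.
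This involves finitely many classical points, with common kernel $J$.
By Chebotarev's theorem we can replace the Galois elements in $\Phi$ by nearby Frobenius elements.
After clearing denominators we obtain $\Phi_N\in J+p^N\wt\Hec$, such that the sequence $\Sat(\Phi_N)$ defines an element $\phi\in\T$ whose value at $z$ is, up to a unit, the value in question.

By Lemma \ref{boundary} and \eqref{compact}, and since $C\cdot\Sat(\Theta)$ is a unit of $\T$, the element $\phi^b$ kills the image of the connecting map of \eqref{ses} into degree $i$.
In the limit over $k$ this map becomes $\HH^{i-1}(M/yM)\to\HH^i(M)$, which is surjective.
So $\phi^b$ kills $\HH^i(M)$, which proves the claim.

Now consider a Zariski closed, conjugation invariant condition on finitely many matrices and scalars.
Its image in the invariant-theoretic quotient is closed, and so it is defined by polynomials in the scalars and in traces of words.
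A tuple which generates a semi-simple algebra has a closed orbit, so it satisfies the condition as soon as these polynomials vanish on it.
We may always add generators of the image algebra of $\wt\rho_z$ to our tuple.
Thus every such condition passes from the classical points to $\wt\rho_z$.
Since flag varieties are proper and Noetherian, this applies to (P1), for the Weil group and the de Rham ideal, as well as to (P2) and (P3).

Property (P3) gives (c).
Property (P2) gives (b) for $v\nmid\p^+$, because $\psi_v$ is de Rham.
The half sums of roots satisfy $\eta_{P'}=\eta_B+\beta-\eta_P$.
So $n$ of the lines in (P1) carry the characters $\xi_k\omega^{1-k}\psi$, for $k=1,\ldots,n$ in this order, and in case (C) the remaining line carries $\omega^{-n}$.
Looking at the eigenvalues of $g$ at $x$ we see that these $n$ characters are distinct and can only occur in the summand $\rho_z\psi$.
Intersecting the flag with this summand gives (a) for the Weil group, and hence for $\Gamma_\p$ by continuity.
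In case (C) the second summand is then isomorphic to the graded piece of dimension $n$, which gives (b) for $v=\p^c$.
\qed

\section{Galois representations and L-invariants}\label{Galois}

\subsection{A dimension estimate}
Let $W\subseteq Z_0$ be closed and irreducible.
By Theorem \ref{lgc} and Lemma \ref{lower} the representation $\rho_W$ is special at every place in $\mathcal{P}$.
As $\rho_W(g)$ is very regular, the restriction of $\rho_W$ to any open subgroup is multiplicity free.
Let $k(W)$ be the number of its constituents on all small open subgroups.
They are the blocks of a Levi subgroup $L$, and $\rho_W$ takes values in its normalizer $H$.

We call $W$ \emph{good} if all $\kappa_i(\rho_W|_{\Gamma_\p})$ are non-zero, and \emph{bad} otherwise.
The condition $\kappa_i\neq0$ means that $\tau(\gamma e_i\gamma'e_{i+1})\neq0$ for some $\gamma\in\Pi$ and $\gamma'\in\Gamma_\p$, so it is open.
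If $W$ is good, then $k(W)=1$, because the image of $\Gamma_\p$ lies in $L$.
If $W\subseteq W'$, then $k(W')\leq k(W)$.

\begin{Pro}\label{estimate}
Let $W\subseteq Z_{0,Q}$ be closed and irreducible and $k=k(W)$.
There is a datum $Q_1\supseteq Q$ such that
$$\exc(W')\leq-(|\mathcal{P}|-1)(k-1)$$
for all $Q'\supseteq Q_1$ and all irreducible $W\subseteq W'\subseteq Z_{0,Q'}$ with $k(W')=k$.
If $k=1$ and $W'$ is bad, then $\exc(W')\leq-2$.
\end{Pro}
\begin{proof}
It is enough to treat $Q'=Q_1$, since a component of $W'\cap Z_{0,Q_1}$ containing $W$ has excess at least $\exc(W')$.
Let $\overline{W}$ be the Zariski closure of the image of $W$ in $\Spec\RR[1/p]$.
By Corollary \ref{surjective} its dimension at any closed point is at least $\dim W$.
We choose a closed point $y\in\overline{W}$ such that $\rho_y$ has $k$ constituents on all small open subgroups, $\rho_y(\sigma_0)$ is very regular and the Frobenius elements at $Q$ are regular under $\rho_y$.
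These are countably many non-empty open conditions, so $y$ exists by Baire's theorem.
We may assume that $\rho_y$ takes values in $H(\Omega)$.

\emph{Choice of $Q_1$.}
Let $\Pi'$ be a small open normal subgroup of $\Pi^\Q$.
The group $\Pi'\cap\ker\omega$ contains the commutators of $\Pi'$ and a power of $\sigma_0$.
So the blocks remain irreducible and distinct on it, and its image spans $\Lie L$.
Let $\Xi$ be the set of its elements all of whose conjugates are regular under $\rho$ and $\rho_y$.
By Remark \ref{regular} the set $\Xi$ is open in $\Pi'\cap\ker\omega$ and $\rho_y(\Xi)$ still spans $\Lie L$.

Let $0\neq\varphi\in\HH^1(\Pi,\h(1))$.
The image of $\Pi'$ under $\rho_y\oplus\omega$ has a reductive Lie algebra.
So it has a central element with $\omega\neq1$, and this element acts on $\h(1)$ by a scalar different from $1$.
Hence $\varphi(\gamma)\neq0$ for some $\gamma\in\Pi'$ in the kernel of $\rho_y\oplus\omega$.
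Choose $\sigma\in\Xi$ with $\tr(\rho_y(\sigma)\varphi(\gamma))\neq0$.
The linear form $\tr(\rho_y(\sigma)\,\cdot\,)$ vanishes on $(\sigma-1)\h$.
So, after replacing $\sigma$ by $\sigma\gamma^{m!}$ with $m$ large if necessary, $\varphi$ is non-zero on the group generated by $\sigma$.
By Chebotarev's theorem $\sigma$ is the limit of the Frobenius elements of a new sequence $(l_N)$.
Adding finitely many such sequences we obtain $Q_1$ such that
\begin{align}\label{dualselmer}
\ker\Big(\HH^1(\Pi_{Q_1},\h(1))\too\prod\nolimits_{\q\in Q_1}\HH^1(\Pi_\q,\h(1))\Big)=0.
\end{align}

\emph{Deformations of $\rho_y$.}
From now on $\Pi$ and $r$ refer to $Q_1$.
Let $\RR^{\mathrm{un}}$ represent the $H$-valued deformations of $\rho_y$ with fixed determinant, which satisfy at each $v\in S$ one of the conditions of Lemma \ref{localdim}.
Let $\RR^\square$ be its version with framings at $S$.
It is a power series ring over $\RR^{\mathrm{un}}$ in $|S|\dim\h-h^0(\Pi,\h)$ variables.
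It is generated over $\widehat\bigotimes_{v\in S}\RR_v$ by
$$\dim\ker\Big(\HH^1(\Pi,\h)\to\prod\nolimits_{v\in S}\HH^1(\Gamma_v,\h)\Big)+\sum\nolimits_{v\in S}h^0(\Gamma_v,\h)-h^0(\Pi,\h)$$
elements.
For a lattice in $\h$ modulo $p^m$ the Selmer groups of $\Pi$ agree with those at level $N$ for almost all $N$.
We apply the Greenberg--Wiles formula to the latter, divide by $m$ and let $m$ grow.
Each $\q$ contributes $h^0(\Pi_\q,\h(1))\leq n-1$.
By \eqref{dualselmer} the number of generators is therefore at most $r(n-1)-\sum_{v\mid\infty}h^0(\Gamma_v,\h)$.

At a complex place $h^0=2\dim\n+n-1$.
At a real place complex conjugation fixes at least $m^2/2$ dimensions in a stable block of size $m$, and $m^2$ dimensions in a pair of swapped blocks.
So there $h^0\geq\dim\n+\lceil n/2\rceil-1$.
In both cases the sum is at least $[F:\Q]\dim\n+\delta$.
Since $h^0(\Pi,\h)\leq k-1$, we get
\begin{align}\label{bound}
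\dim\RR^{\mathrm{un}}\leq r(n-1)-\delta+(k-1)+\sum\nolimits_{v\in S}\Delta_v-[F:\Q]\dim\n.
\end{align}

\emph{Conclusion.}
Let $A$ be the completed local ring of $\overline{W'}$ at $y$.
It is reduced.
Since $k(W')=k$, the representation $\rho_{W'}$ is a sum of representations induced from the stabilizers of the blocks.
The inducing representations have traces $\gamma\mapsto\tau(e_b\gamma)$, where $e_b$ is the sum of the $e_j$ in a block.
These are regular functions on $\overline{W'}$, which are absolutely irreducible pseudocharacters at $y$.
So they come from representations over $A$, and $\tau$ is the trace of an $H$-valued deformation of $\rho_y$ to $A$.

At each generic point of $A$ this deformation is isomorphic to $\rho_{W'}$.
Hence it is special at the places in $\mathcal{P}$, it is killed by de Rham ideals at the other places above $p$, and it has $\kappa_i=0$ if $\rho_{W'}$ does.
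As $A$ is topologically generated by traces, it is a quotient of the corresponding ring $\RR^{\mathrm{un}}$.
Now \eqref{bound} and Lemma \ref{localdim} (a)--(c) give both claims.
\end{proof}

\subsection{Non-vanishing of the extension classes}
We show that the bad locus is a divisor and then that it is empty.

\begin{Lem}\label{purity}
Let $Y$ be a good irreducible component of $Z_0$ with $\exc(Y)=0$.
Every bad $W\subseteq Y$ is contained in a bad $W'\subseteq Y$ of codimension one.
\end{Lem}
\begin{proof}
Let $Z_1$ be a component of $Z$ containing $Y$, and $A_1$ its local ring at the generic point of $Y$.
By Lemma \ref{lower} (a) we have $\dim A_1\geq d_\p(n-1)$.
So $w$ is a system of parameters of $A_1$.
Since $\rho_Y$ is irreducible and the projectors $e_j$ have rank one, $\tau$ is the trace of a representation over $A_1$, whose entries are values of $\tau$ divided by fixed units.
Thus a unit multiple of its cocycle $\kappa_i$ takes values in $\OO(Z_1)$.
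Let $a_{i0},\ldots,a_{id_\p}$ be its coordinates as in Lemma \ref{coordinates}.
They do not all vanish on $Y$, and $\sum_{j\geq0}a_{ij}w_{ij}=0$.
Together with Lemma \ref{lower} (b) this gives
$$P_i\Big(-\sum\nolimits_{j\geq1}a_{ij}w_{ij},\ a_{i0}w\Big)=0.$$
This is a homogeneous relation between the parameters $w$.
Systems of parameters are analytically independent, so all its coefficients vanish on $Y$.
Thus on $Y$ we may substitute unit vectors for $w$.
As $P_i$ is monic, it follows that $a_{i0}\neq0$ on $Y$ and that each $a_{ij}/a_{i0}$ lies in the normalization $A$ of $\OO(Y)$.
We rescale the eigenbasis of $\rho_Y$ such that $a_{i0}=1$ for all $i$.

Let $\mathfrak{r}$ be a prime of $A$ of height one which lies over a good point.
Choose a stable lattice over the discrete valuation ring $A_{\mathfrak{r}}$.
It has a basis of eigenvectors of $g$, and its reduction is irreducible with all $\kappa_i\neq0$.
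So in this basis some $a_{ij}$ is a unit, for each $i$.
By the integrality just proved $a_{i0}$ is a unit.
Hence the lattice is a multiple of the one spanned by our basis, i.e.~$\rho_Y$ has entries in $A_{\mathfrak{r}}$.

Suppose that all $W'\supseteq W$ of codimension one are good.
Then, by normality, $\rho_Y$ has entries in the localization of $A$ at a prime above $W$.
Its reduction $\rho'$ has semi-simplification $\rho_W$, and all $\kappa_i(\rho')$ are non-zero.
Since $W$ is bad, $\rho'$ is not absolutely irreducible.
A proper non-zero subrepresentation is stable under $\Gamma_\p$, so it is spanned by the first $a$ basis vectors for some $0<a<n$.
Therefore $\gamma\mapsto\tau((e_1+\cdots+e_a)\gamma)$ and its complement are pseudocharacters with values in $\OO(W)$.
Specializing them at $x$ contradicts Lemma \ref{weights} (a).
\end{proof}

\begin{Thm}\label{nonsplit}
The classes $\kappa_i(\rho)$ are non-zero for all $i$.
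\end{Thm}
\begin{proof}
The claim is unchanged by base change (cf.~\cite{AC}) to the compositum of $F$ with a cyclic cubic field in which $p$ splits.
So we may assume that $|\mathcal{P}|\geq3$.
Suppose that $x$ is bad.
Among all pairs of a datum $Q$ and a bad $W\subseteq Z_{0,Q}$ choose one with $k(W)$ minimal, and let $Q_1$ be as in Proposition \ref{estimate}.
For $Q'\supseteq Q_1$ every bad $W'\supseteq W$ in $Z_{0,Q'}$ has $k(W')=k(W)$, and so
\begin{align}\label{minustwo}
\exc(W')\leq-2.
\end{align}
By Lemma \ref{lower} (a) a component $Y$ of $Z_{0,Q_1}$ containing $W$ is therefore good.
Applying Proposition \ref{estimate} to $Y$ we find $Q'\supseteq Q_1$ and a good component $Y'\supseteq Y$ of $Z_{0,Q'}$ of excess zero.
Lemma \ref{purity} now yields a bad $W'\supseteq W$ of excess $-1$, contrary to \eqref{minustwo}.
\end{proof}

\subsection{Equality of $\LI$-invariants}
We return to the original field $F$.

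\begin{Pro}\label{tangent}
There is a datum $Q$ with the following properties.
\begin{enumerate}[(a)]
\item The ring $\T$ is the quotient of $\Lambda$ by a regular sequence, and $M$ is quasi-isomorphic to $\T$, placed in degree $q+\delta$.
\item For every $\lambda\in\LI_i(\rho_{\pi,\p})$ there is a homomorphism $\T\to\Omega[\varepsilon]$ which sends $\xi_i/\xi_{i+1}$ to $1+\lambda\varepsilon$.
\end{enumerate}
\end{Pro}
\begin{proof}
By Theorem \ref{nonsplit} we have $k(x)=1$.
We choose $Q$ as in the proof of Proposition \ref{estimate}, with $y=x$.
This time we impose the ordinary condition at $\p$ and the de Rham condition at the other places above $p$.
Let $Z_1$ be a component of $Z$.
By Theorem \ref{lgc} and Corollary \ref{surjective} the ring $\OO(Z_1)$ is a quotient of $\RR^{\mathrm{un}}$.
So we have a surjection
$$\RR_\p\widehat\otimes\RR'\too\OO(Z_1)\widehat\otimes_{\RR^{\mathrm{un}}}\RR^\square,$$
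where $\RR'$ is a power series ring over the tensor product of the other local rings.
By Lemma \ref{localdim} (d) the count leading to \eqref{bound} shows that the source has dimension at most $\dim\Lambda-\delta+|S|(n^2-1)$.
By Lemma \ref{lower} (a) the target has at least this dimension.
Thus $\dim Z_1=\dim\Lambda-\delta$ and the kernel is a minimal prime.
As $\RR_\p$ is a power series ring, the kernel is generated by a prime of $\RR'$.
So every tangent vector of $\RR_\p$ extends to the target, and (b) follows from Lemma \ref{localdim} (d).

Since $Z$ has codimension $\delta$, Lemma 6.2 of \cite{CG} shows that $M$ has cohomology only in degree $q+\delta$.
By \eqref{betti} this module has one generator and $\delta$ relations, which therefore form a regular sequence (cf.~\cite{HT}, Theorem 4.9).
\end{proof}

\begin{Lem}\label{injective}
The map $\HH^{d+1}_\pi(v_i)\to\HH^{d+1}_\pi(\II_i)$ is injective.
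\end{Lem}
\begin{proof}
The proof of Lemma 3.7 of \cite{Ge} gives a spectral sequence
$$E_2^{a,b}=\Ext^a_{G_\p}(V,\St)\otimes\HH^b_\pi(\St)\Longrightarrow\HH^{a+b}_\pi(V),$$
which is functorial in the smooth representation $V$ of finite length.
For $V=v_i$ only the column $a=1$ is non-zero by \cite{Ge}, Theorem 2.8.
This column receives no differentials for any $V$.
Finally, $\Ext^1(v_i,\St)\to\Ext^1(\II_i,\St)$ is injective because $\St$ is not a constituent of $\II_i$.
\end{proof}

The remaining argument is that of \cite{GR} and \cite{BGW2}, with an extra term coming from the Taylor--Wiles variables.

\begin{proof}[Proof of the Main Theorem]
Let $\lambda\in\LI_i(\rho_{\pi,\p})$ and choose $\T\to\Omega[\varepsilon]$ as in Proposition \ref{tangent}.
We keep the names $\xi$ and $\theta$ for the images of these characters.
After scaling $\lambda$ they take values in $R[\varepsilon]$.
For a smooth $R[G_\p]$-module $V$ put
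$$\HH^d_Q(V)=\big(\ulim\HH^d(G(F),\Ah(K_N^\p,V;R/p^m(\epsilon)))\big)_{\ker x},$$
where we localize for the operators away from $\p$.
The integral representations $\St$, $\II_i$ and $\II(1)$ are successive extensions of generalized Steinberg representations.
So their cohomology is finitely generated and commutes with inverting $p$ by \cite{Ge}, Theorem 2.6 and Proposition 3.2.
The proof of Proposition \ref{patched} (a) shows that $\HH^d_Q(V)=\HH^d_\pi(V\otimes\Omega)$ for these $V$.

Let $\Ah_{N,m}$ be the module of functions on $G(\A^{\p,\infty})$, which transform under $K_N^\p$ by $\theta$ and take values in the $R[\varepsilon]/p^m$-dual of $\II(\xi\bmod p^m)$.
It is a self-extension of $\Ah(K_N^\p,\II(1);R/p^m)$, namely the Baer sum of the extensions defined by $\xi$ and by $\theta$ separately.
So it induces a connecting map
$$\partial_\xi+\partial_\theta\colon\HH^d_Q(\II(1))\too\HH^{d+1}_Q(\II(1)).$$
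By Lemma \ref{koszul} the localized $\ulim$ of the cohomology of $\Ah_{N,m}(\epsilon)$ is computed by the Koszul complex of the $U_j-\xi(t_j)$ on $M\otimes_\Lambda\Omega[\varepsilon]$.
By Proposition \ref{tangent} (a) this complex is a shift of
$$\T\otimes^{\mathbf{L}}_{\Lambda[U_1,\ldots,U_{n-1}]}\Omega[\varepsilon].$$
Now $\T$ is the quotient of $\Lambda[U_1,\ldots,U_{n-1}]$ by a regular sequence, and this sequence maps to zero in $\Omega[\varepsilon]$.
So the complex is a sum of shifts of $\Omega[\varepsilon]$.
Hence $\partial_\xi+\partial_\theta=0$ in every degree.

Let $\varphi\in\HH^d_\pi(\St)$ and let $\varphi'$ be its image in $\HH^d_Q(\II(1))$.
The restriction of $\varphi'$ to $\II_i$ vanishes.
The map $\partial_\theta$ is defined at places away from $\p$, so it commutes with this restriction.
Therefore $\partial_\xi\varphi'$ restricts to zero in $\HH^{d+1}_Q(\II_i)=\HH^{d+1}_\pi(\II_i)$.
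But $\partial_\xi$ is the connecting map of the continuous induction of $\xi$, which contains the locally analytic one.
So, up to sign, this restriction is the image of $c_i^{(d)}(\lambda)\varphi$.
By Lemma \ref{injective} we conclude that $c_i^{(d)}(\lambda)=0$ for all $d$.

Thus $\LI_i(\rho_{\pi,\p})\subseteq\LI_i^{(d)}(\pi,\p)^\epsilon$ for all $0\leq d\leq\delta$.
The left hand side is a hyperplane by Theorem \ref{nonsplit}, and the right hand side does not contain $\ord_\p$ by \eqref{ord}.
So they are equal.
\end{proof}

\subsection{Consequences}
\begin{Cor}
Let $\pi$ be as in the Main Theorem.
\begin{enumerate}[(a)]
\item The space $\LI_i^{(d)}(\pi,\p)^\epsilon$ has codimension one and is independent of $d$ and $\epsilon$.
\item Let $E/F$ be a solvable Galois extension with $E$ totally real or CM, and let $\mathfrak{P}\mid\p$.
The $\LI$-invariants of $\pi_E$ at $\mathfrak{P}$ are the preimages of those of $\pi$ under the restriction map $\Hom_{\cont}(E_{\mathfrak{P}}^\times,\Omega)\to\Hom_{\cont}(F_\p^\times,\Omega)$.
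\item The representation $\rho_\pi$ is irreducible, and the monodromy operator of $\rho_{\pi,\p}$ has rank $n-1$.
\end{enumerate}
\end{Cor}
\begin{proof}
Statements (a) and (b) hold for the Fontaine--Mazur invariants.
For (c) note that no $\kappa_i(\rho)$ is crystalline, since none is annihilated by $\ord_\p$.
\end{proof}

Theorem B of \cite{BGW1} is an unconditional exceptional zero formula for the two $p$-adic $L$-functions of $GL_3$ over $\Q$, in terms of automorphic $\LI$-invariants.
Together with the Main Theorem it gives:

\begin{Cor}
For $F=\Q$ and $n=3$ the Greenberg--Benois exceptional zero conjecture, as stated in \cite{BGW1}, holds for both $p$-adic $L$-functions of every $\pi$ as in the Main Theorem.
\end{Cor}

\begin{Rem}\label{ranktwo}
The assumption $n\geq3$ was used only to ensure that $\delta>0$ and in case (B) of Lemma \ref{count}.
So the Main Theorem also holds for $n=2$ and $F$ a CM field, provided that $\p\neq\p^c$ or $2[F_\p:\Q_p]\leq[F:\Q]$.
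For $n=2$ and $F$ totally real it is proved in \cite{GR}.
We do not treat the remaining case, which includes Bianchi forms at an inert prime.
For these Lemma \ref{count} is false.
\end{Rem}

\end{document}
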